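# Superconvergence to arbitrary limits on Wiener chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every random vector in a finite sum of Wiener chaoses is a polynomial function of a finite-dimensional vector that is nondegenerate in Malliavin's sense. Its law has a $C^\infty$ density outside an algebraic hypersurface. We then prove a uniform version: for each $k$, multiplying the law by a suitable normalized polynomial of bounded degree gives a function of bounded $C^k$ norm. Consequently, whatever the limit, convergence in law implies $C^k$ convergence of the densities, along subsequences and away from a hypersurface of bounded degree. The rate is almost linear in the Fortet–Mourier distance. No nondegeneracy is assumed. We also obtain smooth convergence of the densities of Hermite variations in the non-central limit theorem.

## 1. Introduction

Let $X$ be an isonormal Gaussian process over a real separable Hilbert space $\mathfrak H$. Let $\mathcal P_q$ be the sum of the Wiener chaoses of orders $0,\dots,q$. Elements of $\mathcal P=\bigcup_q\mathcal P_q$ are called *Wiener polynomials*. We say that $F\in\mathcal P_q$ has *top kernel* $f\in\mathfrak H^{\odot q}$ if $F-I_q(f)\in\mathcal P_{q-1}$.

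For $F\in\mathcal P_q^d$, write $\mu_F$ for its law, $\Gamma(F)=(\langle DF_i,DF_j\rangle)_{i,j}$ for its Malliavin matrix, and $J=J_F=\det\Gamma(F)$. The vector $F$ is *nondegenerate* if $EJ^{-p}<\infty$ for all $p$. The Fortet–Mourier distance $d_{FM}$ is defined by testing against $1$-Lipschitz functions bounded by $1$.

We ask how regular $\mu_F$ is, and in what sense densities converge when laws do.

### 1.1. Previous results

**General vectors.** Kusuoka [Kus] and Nourdin, Nualart and Poly [NNP] showed that $\mu_F$ is absolutely continuous unless $F$ satisfies a polynomial relation. If $F_n$ converges in law and $\inf_n EJ_{F_n}>0$, then [NNP] also gives convergence of the densities in $L^p$ for $p$ close to $1$.

After improvements in [BKZ] and elsewhere, the best results are those of Kosov and Zhukova [KZ]. An absolutely continuous $\mu_F$ has a density in the Besov space $B^s_{1,\infty}$, where $s=1/(d(q-1)+1)$. Moreover, $d_{TV}\le C\,d_{FM}^{1/(d(q-1)+2)}$ along any sequence with an absolutely continuous limit. These estimates do not show that the density is continuous, or even bounded, near any point.

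**Special vectors.** Pointwise convergence of densities was proved under negative-moment hypotheses for Gaussian limits [HLN] and Gamma limits [BDH]. Herry, Malicet and Poly [HMP1] removed these hypotheses for Gaussian limits. They discovered *superconvergence*: in a fixed chaos, convergence in law to a nondegenerate Gaussian implies uniform convergence of the densities and all their derivatives. They also showed that this fails in sums of chaoses. In [HMP2] they identified all possible limit laws. Moldavskaya [M] recently proved nondegeneracy for Hermite processes of every order.

**Structure.** Kane [Kan] showed that, for a given scale $\varepsilon$, a Gaussian polynomial can be approximated by a polynomial function of boundedly many polynomials that are jointly anticoncentrated at scale $\varepsilon$. The decomposition depends on $\varepsilon$.

### 1.2. New results

The first theorem is an exact reduction to finite dimension.

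**Theorem A.** *Let $F\in\mathcal P_q^d$ be nonconstant.*

1. *There are a nondegenerate vector $G=(I_{q_1}(g_1),\dots,I_{q_m}(g_m))$, with $1\le q_i\le q$, and a polynomial map $h:\mathbb R^m\to\mathbb R^d$ such that $F=h(G)$ almost surely.*
2. *There is a nonzero polynomial $H$ such that $\mu_F$ has a $C^\infty$ density on $\{H\ne0\}$. In particular, if $d=1$, the density is $C^\infty$ outside a finite set.*
3. *If $d=1$, then $s\mapsto E|F|^s$ extends meromorphically to $\mathbb C$, and its poles are negative rational numbers.*

The main results are uniform. Let $\|H\|$ be the sum of the absolute values of the coefficients of a real polynomial $H$. Call $H$ a *unit polynomial* if $\|H\|=1$. Put
$$\|g\|_{k,l}=\max_{|\alpha|\le k}\ \sup_{y\in\mathbb R^d}(1+|y|)^l|\partial^\alpha g(y)|.$$
For a signed measure, a bound on this norm means that it has a $C^k$ density satisfying the bound. Let $\mathcal L_{q,d}$ be the weak closure of the set of laws of all $F\in\mathcal P_q^d$ with $E|F|^2\le1$, over all $\mathfrak H$.

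**Theorem B.** *Given $q,d,k$, there are constants $N$ and $(C_l)_{l\ge0}$ with the following property. For every $\mu\in\mathcal L_{q,d}$ there is a unit polynomial $H$ of degree at most $N$ such that*
$$\|H\mu\|_{k,l}\le C_l\qquad\text{for all }l.$$

**Theorem C.** *Given $q,d,k$ and $\theta\in(0,1)$, there are constants $N$ and $(C_l)_{l\ge0}$ with the following property. For all $\mu,\nu\in\mathcal L_{q,d}$ there is a unit polynomial $H$ of degree at most $N$ such that, for all $l$,*
$$\|H\mu\|_{k,l}+\|H\nu\|_{k,l}\le C_l,\qquad \|H(\mu-\nu)\|_{k,l}\le C_l\,d_{FM}(\mu,\nu)^\theta .$$

**Corollary (superconvergence to arbitrary limits).** *Let $F_n\in\mathcal P_q^d$ converge in law to $\mu$. Fix $k$ and $\theta\in(0,1)$. Every subsequence has a further subsequence for which there is a nonzero polynomial $H$, of degree at most $N(q,d,k,\theta)$, with the following property. On each open set $O$ with compact closure in $\{H\neq0\}$, the laws $\mu$ and $\mu_{F_n}$ (for large $n$) have $C^k$ densities $\rho$ and $\rho_n$, and*
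$$\|\rho_n-\rho\|_{C^k(O)}\le C_O\, d_{FM}(\mu_{F_n},\mu)^\theta .$$
*For $d=1$, the exceptional set $\{H=0\}$ has at most $N$ points.*

The last theorem gives a condition under which there is no exceptional set. Let $\Sigma_r\subset\mathfrak H^{\odot q}$ be the set of sums $\sum_{i\le r}a_i\tilde\otimes b_i$, where $a_i,b_i$ are symmetric tensors of positive order and of norm at most $r$.

**Theorem D.** *Let $q\ge2$. Let $F_n\in\mathcal P_q$ converge in law to $\mu$, and suppose that their top kernels satisfy*
$$\liminf_n\operatorname{dist}(f_n,\Sigma_r)>0\qquad\text{for every }r.$$
*Then $\mu$ has a Schwartz density, and $\|\mu_{F_n}-\mu\|_{k,l}\to0$ for all $k,l$.*

*This applies in particular to the Hermite variations*
$$F_n=\frac1{n\gamma(n)^{q/2}}\sum_{i=1}^n \mathrm{He}_q(\xi_i).$$
*Here $\mathrm{He}_q$ is the $q$th Hermite polynomial, and $(\xi_i)_{i\in\mathbb Z}$ is a stationary standard Gaussian sequence whose covariance $\gamma$ is regularly varying with index $-\alpha$, where $0<\alpha<1/q$.*

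Convergence in law of these variations is the theorem of Dobrushin–Major [DM] and Taqqu [T]. Theorem D also contains the scalar fixed-chaos theorem of [HMP1]. Indeed, along a central limit theorem all nontrivial contractions of $f_n$ tend to zero [NP], so $\langle f_n,g\rangle\to0$ uniformly over $g\in\Sigma_r$.

### 1.3. Why the statements take this form

Let $\xi,\xi_1,\xi_2,\dots$ be independent standard Gaussians, and let $\psi(t)=3t^2-2t^3$.

*Exceptional sets and subsequences are necessary.* For any bounded sequence $c_n$, the variables $c_n+(\xi-c_n)(1-\xi/n)^2$ converge to $\xi$ in $L^2$. Their densities are unbounded near $c_n$.

*The degree $N$ must depend on $k$.* By stationary phase, the characteristic function of $\sum_{j\le 2k}2^{-j}\psi(\xi_j)$ equals $t^{-k}(\sum_y c_ye^{ity}+o(1))$ as $t\to+\infty$. Here $y$ runs over $4^k$ dyadic points and every $c_y\ne0$. The density is not $C^k$ near any of these points, so $N\ge4^k$ already for $q=3$ and $d=1$.

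*Sard's theorem fails in this setting* (compare [Kup]). The Wiener polynomial $\sum_{j\ge1}2^{-j}\psi(j\xi_j)$, viewed as a function on $\ell^2$, has every point of $[0,1]$ as a critical value.

Our proof gives no explicit upper bounds for $N$ or $C_l$.

### 1.4. Method and credit

Section 3 bounds small-ball probabilities of $\|DF\|$ in terms of a finite random compression of the top kernel. It uses Weyl differencing and a Gaussian version of the analytic rank of Gowers–Wolf [GW], with the monotonicity under restriction found in [L]. Gaussian compression and the net argument in Proposition 6 also appear in [HMP1].

Section 4 proves a structure theorem modulo an arbitrary class of negligible quantities. Working modulo decomposable tensors in an ultraproduct is an idea from work on Stillman's conjecture [AH, ESS]. Lemma 5 adapts the minimal-degree argument of Bik, Draisma and Eggermont [BDE].

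Each such decomposition controls only a range of scales. Section 5 shows, by varying the meaning of "negligible", that finitely many of them control all scales. This step gives the uniformity in Theorems B and C.

## 2. Preliminaries

We may take $\mathfrak H=\ell^2$. We use the following standard facts, all with constants independent of $\mathfrak H$; see [N].

The space $\mathcal P$ is closed under products, under $(U,V)\mapsto\langle DU,DV\rangle$, and under $\delta D$, where $\delta$ is the divergence. On $\mathcal P_q$, all $L^p$ and Malliavin–Sobolev norms with $1\le p<\infty$ are equivalent. The product formula gives
$$I_a(u)I_b(v)-I_{a+b}(u\tilde\otimes v)\in\mathcal P_{a+b-1}.$$

The Carbery–Wright inequality [CW] states that, for nonzero $U\in\mathcal P_q$,
$$P(|U|\le\varepsilon\|U\|_2)\le C_q\,\varepsilon^{1/q}.\tag{1}$$
In particular, a tight family in $\mathcal P_q$ is bounded in $L^2$.

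Finally, by compactness, $\|H_1H_2\|\ge c\|H_1\|\|H_2\|$ for polynomials of bounded degree on $\mathbb R^d$.

**Lemma 1.** *Let $k\ge0$ and $N\ge1$ be integers. Put $r=k+d+1$ and $p=8r+1$. Let $F\in\mathcal P_q^d$ satisfy $E|F|^2\le N$. Let $H$ be a unit polynomial of degree at most $N$ such that*
$$P\big(J\le\varepsilon,\ |H(F)|>\varepsilon^{1/N}\big)\le N\varepsilon^p\tag{2}$$
*for all $\varepsilon\in(0,1]$. Then, with $A=5rN+r$,*
$$\|H^A\mu_F\|_{k,l}\le C(q,d,k,l,N)\qquad\text{for all }l.$$

*Proof.* Letting $\varepsilon\to0$ in (2) shows that $H(F)=0$ almost surely on $\{J=0\}$. We also have
$$E\big[H(F)^{10rN}J^{-4r};\,J>0\big]\le C.\tag{3}$$
Indeed, by (2) and Cauchy–Schwarz, the event $\{\varepsilon/2<J\le\varepsilon\}$ contributes at most $C\varepsilon^{-4r}(\varepsilon^{10r}+\varepsilon^{p/2})$. This is summable over $\varepsilon=2^{-j}$. The event $\{J>1\}$ contributes at most $C$.

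Let $u_i=\sum_j(\operatorname{adj}\Gamma(F))_{ij}DF_j$, so that $\langle D\phi(F),u_i\rangle=J\,\partial_i\phi(F)$. Consider variables of the form
$$V=\chi(J/\varepsilon)\,J^{-b}H(F)^aR.$$
Here $R\in\mathcal P$, and $\chi$ is smooth, zero on $(-\infty,1]$ and constant on $[2,\infty)$. For smooth $\phi$ that is bounded with bounded derivatives, duality gives
$$E[\partial_i\phi(F)V]=E[\phi(F)\,T_iV],\qquad T_iV=\frac VJ\,\delta(u_i)-\Big\langle D\frac VJ,u_i\Big\rangle .$$
We have $D\chi(J/\varepsilon)=\chi_1(J/\varepsilon)J^{-1}DJ$ with $\chi_1(s)=s\chi'(s)$. Hence $T_iV$ is a finite sum of terms of the same form. In these terms $b$ increases by at most $2$, $a$ decreases by at most $1$, and the new $\chi$ and $R$ do not depend on $\varepsilon$. The degrees and norms of the new $R$ remain bounded.

Start from $V=\chi(J/\varepsilon)H(F)^AQ(F)$, where $Q$ is a monomial and $\chi=1$ on $[2,\infty)$. Integrate by parts at most $r$ times, apply Cauchy–Schwarz and (3), and let $\varepsilon\to0$. This gives
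$$|E[\partial^\alpha\phi(F)\,Q(F)H(F)^A]|\le C_Q\|\phi\|_\infty\qquad(|\alpha|\le r).$$
So the Fourier transform of $QH^A\mu_F$ is at most $C_Q(1+|t|)^{-k-d-1}$ in modulus. Fourier inversion bounds $\|QH^A\mu_F\|_{k,0}$. Since $Q$ is an arbitrary monomial, the Leibniz rule gives the weighted bounds. ∎

With $H=1$, this recovers the classical fact that a nondegenerate vector has a Schwartz density.

## 3. A small-ball inequality for the gradient

Let $T$ be an element of a Hilbert tensor product with $q$ factors. Let $Y^1,\dots,Y^q$ be independent isonormal processes over the factors. Define $T(Y^1,\dots,Y^q)$ by extending $v_1\otimes\dots\otimes v_q\mapsto\prod_aY^a(v_a)$ to a linear isometry into $L^2$. Evaluation in only some of the slots is defined in the same way. For $\lambda>0$, put
$$\beta_T(\lambda)=E\,e^{i\lambda T(Y^1,\dots,Y^q)}=E\exp\Big(-\frac{\lambda^2}2\big\|T(Y^1,\dots,\,\cdot\,,\dots,Y^q)\big\|^2\Big).$$
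The second formula holds with any one slot left open. It shows that $\beta_T$ is positive and nonincreasing in $\lambda$. It also shows that applying an orthogonal projection in one slot cannot decrease $\beta_T(\lambda)$. The same is then true of projections in all slots.

**Lemma 2.** *Let $q\ge2$. There is $c_q>0$ such that every $F\in\mathcal P_q$ with top kernel $f$ satisfies*
$$\big(E\,e^{-\lambda^2\|DF\|^2/2}\big)^{2^{q-1}}\le\beta_f(c_q\lambda).$$

*Proof.* Both sides are continuous in $F$. We may therefore assume that $F$ is a polynomial $R$ of a finite-dimensional standard Gaussian vector. The homogeneous part of $R$ of degree $q$ is $f(x,\dots,x)$.

Let $s=q-1$, and let $X_1,\dots,X_s,Y$ be independent standard Gaussian vectors. Then
$$E\,e^{-\lambda^2\|DF\|^2/2}=E\,e^{i\lambda\varphi},\qquad \varphi=\Big\langle\nabla R\Big(\frac{X_1+\dots+X_s}{\sqrt s}\Big),Y\Big\rangle .$$
For any real phase $\varphi$, Cauchy–Schwarz gives
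$$|Ee^{i\lambda\varphi}|^2\le E\,|E_{X_a}e^{i\lambda\varphi}|^2=Ee^{i\lambda(\varphi-\varphi')},$$
where $\varphi'$ is obtained by replacing $X_a$ with an independent copy $X_a'$. Apply this successively for $a=1,\dots,s$. The final phase is an $s$-fold difference of a polynomial of degree at most $s$. It equals
$$q!\,s^{-s/2}f(X_1-X_1',\dots,X_s-X_s',Y).$$
This proves the lemma with $c_q=q!(2/s)^{s/2}$. ∎

**Lemma 3.** *Let $q\ge2$ and $k\ge1$ be integers, and let $M=k+1$. There is a nonzero homogeneous polynomial $\Phi$ on $(\mathbb R^M)^{\otimes q}$, of degree $b\ge k$, such that*
$$|\Phi(S)|\,\beta_S(\lambda)\le\lambda^{-k}|S|^{b-k}\qquad\text{for all }S\text{ and all }\lambda>0.$$

*Proof.* For $t\in(\mathbb R^M\setminus\{0\})^{q-1}$, put $u_S(t)=S(t_1,\dots,t_{q-1},\cdot)\in\mathbb R^M$. For each $t$, the linear map $S\mapsto u_S(t)$ is onto. By parametric transversality, the set of $S$ for which $0$ is a critical value of $u_S$ has measure zero. This set is a semialgebraic cone containing the origin. It therefore lies in the zero set of a nonzero homogeneous polynomial $\Phi_0$ of positive degree.

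Let $K=\{t:1\le|t_a|\le2\text{ for all }a\}$, and let $\Delta_I(S,t)$ be the $M\times M$ minors of the Jacobian of $u_S$. Apply the Łojasiewicz inequality [BCR, Corollary 2.6.7] on the compact set $\{|S|=1\}\times K$. It gives an integer $A\ge1$ and $c>0$ such that
$$\max\Big(|u_S(t)|,\ \max_I|\Delta_I(S,t)|\Big)\ge\tau:=c|\Phi_0(S)|^A .$$
We may assume $\tau\le1$. Fix $S$ with $|S|=1$ and $\tau>0$.

The integral of $|u_S|^{-k}$ over $K\cap\{|u_S|\ge\tau\}$ is at most $C\tau^{-k}$. On $K\cap\{|\Delta_I|\ge\tau\}$, fix the coordinates outside $I$ and apply the area formula in the other $M$ coordinates. By Bézout's theorem, each value has at most $(q-1)^M$ nonsingular preimages. This set therefore contributes at most
$$C\tau^{-1}\int_{|y|\le2^{q-1}}|y|^{-k}\,dy\le C\tau^{-1},$$
since $k<M$. Thus $\int_K|u_S|^{-k}\le C\tau^{-k}$.

The map $u_S$ is linear in each $t_a$. Polar coordinates and $k<M$ therefore give $E|u_S(t)|^{-k}=C\int_K|u_S|^{-k}$ when $t$ is standard Gaussian. As $e^{-x^2/2}\le C|x|^{-k}$, we get $\beta_S(\lambda)\le C\lambda^{-k}\tau^{-k}$.

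Take $\Phi$ to be a small positive multiple of $\Phi_0^{Ak}$. This proves the claim for $|S|=1$. The general case follows from $\beta_S(\lambda)=\beta_{S/|S|}(\lambda|S|)$. ∎

Let $Y^a_i$, for $1\le a\le q$ and $i\ge1$, be independent isonormal processes over $\mathfrak H$. The *compression* of $f\in\mathfrak H^{\otimes q}$ is the random tensor
$$Z^M(f)=\big(f(Y^1_{i_1},\dots,Y^q_{i_q})\big)_{1\le i_1,\dots,i_q\le M}\in(\mathbb R^M)^{\otimes q}.$$
Its entries are Wiener polynomials in the $Y^a_i$, of degree at most $q$ and with $L^2$ norm $\|f\|$.

**Proposition 4.** *For all integers $q,k\ge1$, there are $M$, $C$ and a nonzero polynomial $\Phi$ on $(\mathbb R^M)^{\otimes q}$ with the following property. For every $F\in\mathcal P_q$ with top kernel $f$, and every $\varepsilon>0$,*
$$\|\Phi(Z^M(f))\|_2\ P(\|DF\|\le\varepsilon)^{2^{q-1}}\le C(1+\|f\|)^C\varepsilon^k .$$

*Proof.* If $q=1$, then $DF=f$, and we take $M=1$ and $\Phi(z)=z^k$.

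For $q\ge2$, take $M,\Phi,b$ from Lemma 3. Write $Z=Z^M(f)$. We may assume $\|\Phi(Z)\|_2>0$. Let $L=2qb+1$ and $Z^*=Z^{LM}(f)$. The diagonal blocks $Z_1,\dots,Z_L$ of $Z^*$ are independent copies of $Z$.

Let $t_1,\dots,t_q$ be independent standard Gaussian vectors in $\mathbb R^{LM}$, independent of the $Y^a_i$. Given these vectors, the processes $|t_a|^{-1}\sum_it_{a,i}Y^a_i$ are independent and isonormal. Hence
$$E\,\beta_{Z^*}(\lambda)=E\,\beta_f(\lambda|t_1|\cdots|t_q|)\ge c\,\beta_f(\lambda),\qquad c=P(|t_1|\le1)^q .$$
By monotonicity under projections, $\beta_{Z^*}\le\beta_{Z_j}$ for each $j$. So $\beta_{Z^*}\le\prod_j\beta_{Z_j}^{1/L}$. Independence and Lemma 3 now give
$$c\,\beta_f(\lambda)\le\lambda^{-k}\Big(E\big[|Z|^{(b-k)/L}|\Phi(Z)|^{-1/L}\big]\Big)^L\le \frac{C\lambda^{-k}\|f\|^{b-k}}{\|\Phi(Z)\|_2}.$$
The last step uses Cauchy–Schwarz and (1). It is valid because $\Phi(Z)$ has degree at most $qb$ and $2/L<1/(qb)$.

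Finally, $P(\|DF\|\le\varepsilon)\le e^{1/2}Ee^{-\|DF\|^2/(2\varepsilon^2)}$. Apply Lemma 2 with $\lambda=1/\varepsilon$. ∎

The bound does not involve the lower-order part of $F$.

## 4. Structure modulo negligible quantities

### 4.1. Cuts

Fix an ultrafilter $\mathcal U$ on $\mathbb N$, possibly principal. In this section, numbers, tensors, polynomials and random variables are sequences indexed by $n$, and we suppress the index. Every relation is understood to hold for $\mathcal U$-almost all $n$. *Fixed* means independent of $n$. **Degrees, tensor orders, exponents and numbers of terms are always fixed.**

Numbers form the ordered field $\mathbb R^{\mathbb N}/\mathcal U$. A number is *infinitesimal* if it tends to $0$ along $\mathcal U$. A *cut* is a set $\mathcal N$ of infinitesimals, containing $0$, such that
$$x\in\mathcal N,\quad |y|\le|x|^{1/2}\quad\Longrightarrow\quad y\in\mathcal N .$$
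Fix a cut, and call its elements *negligible*. Call $x$ *moderate* if $x=0$ or $1/x\notin\mathcal N$.

Both classes are preserved when the absolute value is decreased or raised to a fixed positive power. Bounded numbers are moderate. Since $|x+y|$ and $|xy|$ are at most $\max(2,|x|,|y|)^2$, the moderate numbers form a ring $\mathcal M$.

The set $\mathcal N$ is closed under addition, because $2|x|\le|x|^{1/2}$ for infinitesimal $x$. If $x\in\mathcal N$ and $0\ne y\in\mathcal M$, then $1/|y|>|x|^{1/2}$, so $|xy|\le|x|^{1/2}$. Thus $\mathcal N$ is an ideal of $\mathcal M$. Every element of $\mathcal M\setminus\mathcal N$ is invertible in $\mathcal M$. Hence
$$\mathbb K=\mathcal M/\mathcal N$$
is a field containing $\mathbb R$.

A tensor is called moderate or negligible if its norm is. For a Wiener polynomial we use its $L^2$ norm. By the equivalence of norms, products and the operation $\langle D\cdot,D\cdot\rangle$ preserve moderateness. They give a negligible result when one factor is negligible and the other is moderate.

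If $\mathcal U$ is principal, all objects are ordinary ones, every object is moderate, and negligible means zero. That case is enough for Theorem A.

### 4.2. Free families are nondegenerate

Let $V_j$ be the $\mathcal M$-module of moderate symmetric tensors of order $j\ge1$. Call $f\in V_j$ *decomposable* if
$$f=\sum_{i=1}^r a_i\tilde\otimes b_i+e,$$
where $r\ge0$ is fixed, the $a_i,b_i$ are moderate symmetric tensors of positive order, and $e$ is negligible. The decomposable tensors form a submodule $V_j^{\rm dec}$ containing $\mathcal NV_j$. So $V_j/V_j^{\rm dec}$ is a vector space over $\mathbb K$.

A finite family of moderate symmetric tensors of positive order is *free* if, for each $j$, its members of order $j$ are linearly independent in $V_j/V_j^{\rm dec}$.

**Lemma 5.** *If $f\in V_q$ is not decomposable, then $\Phi(Z^M(f))$ is not negligible, for every fixed $M$ and every fixed nonzero real polynomial $\Phi$.*

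*Proof.* Write $Z=Z^M(f)$. Suppose that $\Phi(Z)$ is negligible for some fixed nonzero $\Phi$, and choose such a $\Phi$ of least degree. It is not constant, so $\partial_{\mathbf i}\Phi\neq0$ for some $\mathbf i=(i_1,\dots,i_q)$. By minimality, $U=\partial_{\mathbf i}\Phi(Z)$ is not negligible.

Let $D^a$ be the Malliavin derivative with respect to $Y^a_{i_a}$, with its value placed in the $a$th tensor slot. For nonempty $B\subset[q]=\{1,\dots,q\}$, put $D^B=\prod_{a\in B}D^a$. If $j_a=i_a$ for all $a\in B$, then $D^BZ_{\mathbf j}$ is $f$ evaluated in the slots outside $B$. Otherwise it is zero. In particular, $D^{[q]}Z_{\mathbf j}=\mathbf 1_{\mathbf j=\mathbf i}\,f$. The chain rule gives
$$D^{[q]}\Phi(Z)=Uf+\sum_{s\ge2}\ \sum_{\{B_1,\dots,B_s\}}\ \sum_{\mathbf j_1,\dots,\mathbf j_s}(\partial_{\mathbf j_1}\cdots\partial_{\mathbf j_s}\Phi)(Z)\ \bigotimes_{v=1}^sD^{B_v}Z_{\mathbf j_v},\tag{4}$$
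where the middle sum runs over partitions of $[q]$ into $s$ blocks.

The left side has negligible $L^2$ norm. Each scalar coefficient and each factor $D^{B_v}Z_{\mathbf j_v}$ has moderate $L^2$ norm.

By (1), there is a fixed $c>0$ with $P(|U|\ge c\|U\|_2)\ge1/2$. By Chebyshev's inequality, we can therefore choose, for each $n$, a sample point at which:

- the identity (4) holds and $|U|\ge c\|U\|_2$;
- the left side, the scalar coefficients and the tensor factors all have norm at most a fixed multiple of their $L^2$ norms.

At this point $1/U$ is moderate. Divide (4) by $U$ and symmetrize. Every term in the sum has at least two factors of positive order, so $f$ is decomposable. This is a contradiction. ∎

**Proposition 6.** *Let $g_1,\dots,g_m$ be a free family, with $g_i$ of order $q_i\le q$. Put $G_i=I_{q_i}(g_i)$, and let $\sigma^2$ be the least eigenvalue of $\Gamma(G)$. Then $E\sigma^{-p}$ is finite and moderate for every fixed $p>0$.*

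*Proof.* Below, $p$ is an arbitrary fixed positive integer. The symbol $A_p$ denotes a moderate number that may change from line to line. It does not depend on $\varepsilon$ or on the unit vectors considered. The variable $B=(\sum_i\|DG_i\|^2)^{1/2}$ has moderate moments of all orders.

*Step 1: one order.* Fix an order $j$ that occurs in the family. For a unit vector $c$, put $g_c=\sum_{q_i=j}c_ig_i$. Take $M,\Phi$ from Proposition 4, for order $j$ and $k=2^{j-1}p$.

For each $n$, choose $c^*$ minimizing the continuous function $c\mapsto\|\Phi(Z^M(g_c))\|_2$ on the unit sphere. Some coordinate of $c^*$ is not negligible, so $g_{c^*}$ is not decomposable. By Lemma 5, the minimum is not negligible. Proposition 4 gives
$$P(\|DU\|\le\varepsilon)\le A_p\varepsilon^p\qquad(\varepsilon>0)\tag{5}$$
for every unit vector $c$ and every $U\in\mathcal P_j$ with top kernel $g_c$.

*Step 2: mixed orders.* We claim that
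$$\sup_{|a|=1}P(\|D(a\cdot G)\|\le\varepsilon)\le A_p\varepsilon^p\qquad(\varepsilon>0).\tag{6}$$
It suffices to treat $\varepsilon$ below a fixed constant. Put $\varepsilon_j=\varepsilon^{3^{j-q-1}}$, so that $\varepsilon_{j+1}=\varepsilon_j^3$ and $\varepsilon_{q+1}=\varepsilon$. Assume $q\varepsilon_1<1$.

Let $a^{(j)}=(a_i)_{q_i=j}$. Since $|a|=1$, there is a $j\le q$ with $|a^{(j)}|\ge\varepsilon_j$. Take the largest such $j$, and put
$$U=|a^{(j)}|^{-1}\sum_{q_i\le j}a_iG_i.$$
The blocks of $a$ of order above $j$ have total norm at most $q\varepsilon_j^3$. So, if $\|D(a\cdot G)\|\le\varepsilon$ and $B\le1/\varepsilon_j$, then
$$\|DU\|\le\frac{\varepsilon+q\varepsilon_j^2}{\varepsilon_j}\le(q+1)\varepsilon_j .$$
By (5) and Markov's inequality for $B$, the probability in (6) is at most $A_s\varepsilon_j^s\le A_s\varepsilon_1^s$ for any fixed $s$. Taking $s=3^qp$ proves (6).

*Step 3: a net.* For $\varepsilon\le1$, take an $\varepsilon^2$-net of the unit sphere with at most $C\varepsilon^{-2m}$ points. If $\sigma\le\varepsilon$ and $B\le1/\varepsilon$, some point $a$ of the net satisfies $\|D(a\cdot G)\|\le2\varepsilon$. Use (6) with exponent $p+2m$, a union bound, and Markov's inequality for $B$. This gives $P(\sigma\le\varepsilon)\le A_p\varepsilon^p$. Since $p$ is arbitrary, integration proves the proposition. ∎

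### 4.3. Free families generate

**Lemma 7.** *Let $F_1,\dots,F_d\in\mathcal P_q$ be moderate. There are a free family $g_1,\dots,g_m$ of orders $q_i\le q$, and polynomials $h_1,\dots,h_d$ with moderate coefficients, such that each $F_i-h_i(G)$ is negligible. Here $G=(I_{q_i}(g_i))_{i\le m}$.*

*Proof.* We use induction on $q$, for all $d$ at once. For $q=0$, take $m=0$.

Let $q\ge1$, and let $f_i$ be the top kernel of $F_i$. Choose $g_1,\dots,g_s$ among the $f_i$ so that their classes form a basis of the span of the $f_i$ in $V_q/V_q^{\rm dec}$. Then
$$f_i=\sum_{v\le s}c_{iv}g_v+\sum_w a_{iw}\tilde\otimes b_{iw}+e_i,$$
with $c_{iv},a_{iw},b_{iw}$ moderate and $e_i$ negligible. Writing $I$ for the multiple integral of the appropriate order, the product formula gives
$$F_i=\sum_{v\le s}c_{iv}I(g_v)+\sum_wI(a_{iw})I(b_{iw})+R_i+I(e_i),$$
where $R_i\in\mathcal P_{q-1}$ is moderate.

Apply the induction hypothesis to the finite family consisting of all $I(a_{iw})$, $I(b_{iw})$ and $R_i$. It gives a free family of orders less than $q$. Adjoining $g_1,\dots,g_s$ keeps the family free, since freeness is checked separately in each order. ∎

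### 4.4. Critical values

The next lemma is the standard algebraic form of Sard's theorem.

**Lemma 8.** *Let $h\in\mathbb K[x_1,\dots,x_m]^d$. Let $\mathfrak a$ be the ideal generated by the $d\times d$ minors of its Jacobian, with $\mathfrak a=0$ if $m<d$. There is a nonzero $H\in\mathbb K[y_1,\dots,y_d]$ with $H\circ h\in\mathfrak a$.*

*Proof.* If $\mathfrak a$ is the unit ideal, take $H=1$. Otherwise, let $\mathfrak p$ be one of the finitely many minimal primes over $\mathfrak a$. Let $\mathbb L$ be the fraction field of $\mathbb K[x]/\mathfrak p$.

Suppose the images of $h_1,\dots,h_d$ in $\mathbb L$ were algebraically independent over $\mathbb K$. In characteristic zero, the derivations $\partial/\partial h_i$ extend to $\mathbb K$-derivations of $\mathbb L$. By the chain rule, the Jacobian would then have rank $d$ over $\mathbb L$. This is impossible, because its $d\times d$ minors vanish in $\mathbb L$.

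So there is a nonzero $H_{\mathfrak p}$ with $H_{\mathfrak p}\circ h\in\mathfrak p$. The product of these compositions lies in $\sqrt{\mathfrak a}$. Take $H$ to be a suitable power of $\prod_{\mathfrak p}H_{\mathfrak p}$. ∎

**Proposition 9.** *Let $F\in\mathcal P_q^d$ be moderate. There are a unit polynomial $H$ and a negligible number $\eta\ge0$ with the following property. For each fixed $s\ge1$ there is a moderate $A_s\ge1$ such that*
$$P\big(J\le u,\ |H(F)|>u^{1/4}\big)\le A_su^s\qquad\text{for all }u>0\text{ with }u\ge\eta .\tag{7}$$

*Proof.* Take $G$ and $h$ from Lemma 7. Define $\sigma$ as in Proposition 6, with $\sigma=1$ if $m=0$. Let $\Delta_I$ be the $d\times d$ minors of the Jacobian $h'$.

Apply Lemma 8 to the reduction of $h$ modulo $\mathcal N$, and lift the resulting identity to $\mathcal M$. Since $F-h(G)$ is negligible, we obtain
$$H(F)=\sum_Ib_I(G)\Delta_I(G)+R_1 .$$
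Here $H$ and the $b_I$ have moderate coefficients, $\|H\|$ is not negligible, and $R_1$ is a negligible Wiener polynomial. Dividing by $\|H\|$, we may assume that $H$ is a unit polynomial.

We have $\Gamma(h(G))=h'(G)\Gamma(G)h'(G)^{\mathsf T}$. The Cauchy–Binet formula gives
$$\sigma^{2d}\sum_I\Delta_I(G)^2\le\det\Gamma(h(G))=J+R_2,$$
where $R_2$ is a negligible Wiener polynomial. Put $\eta=\|R_1^2\|_2+\|R_2\|_2$. By Cauchy–Schwarz,
$$H(F)^2\le W\,(J+\eta),\qquad W=2\sigma^{-2d}\Big(1+\frac{|R_2|}\eta\Big)\sum_Ib_I(G)^2+\frac{2R_1^2}\eta,$$
with the convention $0/0=0$.

The variables $R_2/\eta$ and $R_1^2/\eta$ have bounded moments of every order. By Proposition 6 and Hölder's inequality, all moments of $W$ are moderate. On the event in (7), we have $2W>u^{-1/2}$. So Markov's inequality gives (7) with $A_s=1+E(2W)^{2s}$. ∎

## 5. Passing to all scales

Estimate (7) is useful only when $u$ lies between $\eta$ and a negative power of $A_s$. We now remove both restrictions.

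**Theorem 10.** *For all positive integers $q,d,p$ there is an integer $N$ with the following property. For every $F\in\mathcal P_q^d$ with $E|F|^2\le1$, there is a unit polynomial $H$ of degree at most $N$ such that (2) holds for all $\varepsilon\in(0,1]$.*

*Proof.* The required property becomes weaker as $N$ increases. Suppose the theorem is false. For each $n$, choose $F_n$ for which it fails with $N=n$. Fix a nonprincipal ultrafilter and use the conventions of Section 4.1. The sequence $F=(F_n)$ is bounded, so it is moderate for *every* cut.

Call a sequence of sets $S_n\subset[0,1]$ *good* if there are a fixed $N$ and unit polynomials $H_n$ of degree at most $N$ such that, for almost all $n$, the pair $(F_n,H_n)$ satisfies (2) for all $\varepsilon\in S_n\setminus\{0\}$. This definition involves no cut. By the choice of $F_n$,
$$[0,1]\text{ is not good.}$$
Subsets of good sets are good. For fixed $c>0$, the interval $[c,1]$ is good: take $H=1$ and $N\ge c^{-p}$.

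**(a) The union of two good sets is good.** Let $H_1,H_2$ be the corresponding polynomials, with a common $N$. Put $H=H_1H_2/\|H_1H_2\|$. Then $H=H_1Q$, where $Q$ has bounded coefficients.

If $|H(F)|>\varepsilon^{1/(2N)}$, then $|H_1(F)|>\varepsilon^{1/N}$ or $|Q(F)|>\varepsilon^{-1/(2N)}$. By Markov's inequality, the second event has probability at most $C\varepsilon^p$, with $C$ fixed. So $H$ works on the first set after enlarging $N$. By symmetry, it also works on the second.

**(b) For every cut, there are a negligible $\eta\ge0$ and a non-negligible $\kappa\in(0,1]$ such that $[\eta,\kappa]$ is good.** Apply Proposition 9 with $s=p+1$, and put $\kappa=1/A_{p+1}$. For $\varepsilon\le\kappa$ we have $A_{p+1}\varepsilon^{p+1}\le\varepsilon^p$.

**(c) For every number $t\in(0,1]$, the interval $[t^2,t]$ is good.** This is clear unless $t$ is infinitesimal. In that case, apply Proposition 9 with the cut
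$$\mathcal N_t=\{x:\ |x|\le t^c\text{ for some fixed }c>0\}.$$
Then $\eta\le t^c$ for some fixed $c\in(0,1]$. Since $t$ is negligible, each moderate number $A_s$ is at most $1/t$.

For $\varepsilon\in[t^2,t]$, put $u=\varepsilon^{c/2}$. Then $u\ge\max(\varepsilon,\eta)$, so (7) gives
$$P\big(J\le\varepsilon,\ |H(F)|>\varepsilon^{c/8}\big)\le t^{-1}\varepsilon^{cs/2}\le\varepsilon^{cs/2-1}.$$
Choose a fixed $s\ge2(p+1)/c$. This proves (c).

**Conclusion.** Define
$$\mathcal N=\{x:\ |x|\le1\text{ and }[\,|x|,1]\text{ is not good}\}.$$
This set contains $0$ and consists of infinitesimals. Let $x\in\mathcal N$ and $|y|\le|x|^{1/2}$. If $[\,|y|,1]$ were good, then $y\ne0$, and $[y^2,1]$ would be good by (a) and (c). That interval contains $[\,|x|,1]$, which is not good. Hence $y\in\mathcal N$, and $\mathcal N$ is a cut.

Apply (b) to this cut. The interval $[\eta,\kappa]$ is good. So is $[\kappa,1]$, because $\kappa\notin\mathcal N$. By (a), $[\eta,1]$ is good. This contradicts $\eta\in\mathcal N$. ∎

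## 6. Proofs of the main results

### Proof of Theorem A

Use Section 4 with a principal ultrafilter, so that negligible means zero. Lemma 7 gives $F=h(G)$. Since $\det\Gamma(G)\ge\sigma^{2m}$, Proposition 6 shows that $G$ is nondegenerate. This proves part 1.

In Proposition 9 we now have $\eta=0$. So a single polynomial $H$ satisfies (2) for every $p$, with $N$ depending on $p$ and $F$. By Lemma 1, for each $k$ there is an $A$ such that $H^A\mu_F$ is of class $C^k$. This proves part 2.

For part 3, write $E|F|^s=\int|h|^s\rho_G$, where $\rho_G$ is the Schwartz density of $G$. For a nonzero real polynomial $h$, the tempered distribution $|h|^s=(h^2)^{s/2}$ extends meromorphically in $s$, by Bernstein [Be]. Its poles are negative rationals, by Kashiwara [Kas]. Pairing it with $\rho_G$ proves the claim. ∎

### Proof of Theorem B

For $\mu=\mu_F$, combine Theorem 10 with Lemma 1, and normalize $H^A$.

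For a weak limit $\mu$ of such laws $\mu_n$, apply this case with $k+1$ in place of $k$. Pass to a subsequence along which the unit polynomials $H_n$ converge to some $H$. Then $H_n\mu_n\to H\mu$ in the sense of distributions. The Arzelà–Ascoli theorem gives the required bounds for $H\mu$. ∎

### Proof of Theorem C and the Corollary

Put $\tau=\sqrt\theta$, and choose an integer $k'$ with $(1-\tau)k'\ge k+d+2$. Apply Theorem B with order $k'$ to $\mu$ and to $\nu$. Let $H$ be the normalized product of the two polynomials. Theorem B holds for every weight $l$, so $\|H\mu\|_{k',l}$ and $\|H\nu\|_{k',l}$ are uniformly bounded for every $l$.

Let $Q$ be a monomial, and put $w=QH(\mu-\nu)$. The preceding bounds give
$$|\hat w(t)|\le C_Q(1+|t|)^{-k'}.\tag{8}$$
Put $\zeta=d_{FM}(\mu,\nu)/2\le1$. We may assume $\zeta>0$. Cut off the test function $e^{it\cdot y}Q(y)H(y)$ smoothly at radius $R\ge1$. Moments of each order are uniformly bounded on $\mathcal L_{q,d}$. So, with $b=1+\deg(QH)$ and any $s>0$,
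$$|\hat w(t)|\le C_Q(1+|t|)R^b\zeta+C_{Q,s}R^{-s}.$$
Taking $R=\zeta^{-(1-\tau)/b}$ and $s$ large gives
$$|\hat w(t)|\le C_Q(1+|t|)\,\zeta^\tau .\tag{9}$$
Raise (8) to the power $1-\tau$, raise (9) to the power $\tau$, and multiply. We obtain
$$|\hat w(t)|\le C_Q\,\zeta^\theta(1+|t|)^{-k-d-1}.$$
Fourier inversion and the Leibniz rule prove Theorem C.

For the Corollary, the sequence $F_n$ is bounded in $L^2$ by (1). After rescaling, its laws and $\mu$ lie in $\mathcal L_{q,d}$. Apply Theorem C to each pair $(\mu_{F_n},\mu)$, obtaining unit polynomials $H_n$. Extract a subsequence along which $H_n\to H$. On $O$, the functions $1/H_n$ are bounded in $C^k$ for large $n$. Dividing by $H_n$ gives the result. ∎

### Proof of Theorem D

Fix a positive integer $p$. We claim that
$$\limsup_n\ \sup_{\varepsilon>0}\ \varepsilon^{-p}P(\|DF_n\|\le\varepsilon)<\infty .$$
If not, pass to a subsequence along which the supremum tends to infinity. Take a nonprincipal ultrafilter and the cut of all infinitesimals, for which moderate means bounded.

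By (1), the sequence $f=(f_n)$ is moderate. By hypothesis, it is not decomposable. Lemma 5 and Proposition 4 then bound the supremum by a fixed constant for almost all $n$. This is a contradiction, and the claim follows.

Lemma 1 with $H=1$ now shows that $\|\mu_{F_n}\|_{k+1,l+1}$ is bounded for large $n$. Weak convergence and the Arzelà–Ascoli theorem give convergence in $\|\cdot\|_{k,l}$. Since $k$ and $l$ are arbitrary, the limit has a Schwartz density.

It remains to check the hypothesis for Hermite variations. Write $\xi_i=X(e_i)$, so that
$$f_n=\frac1{n\gamma(n)^{q/2}}\sum_{i=1}^ne_i^{\otimes q}.$$
For a compactly supported step function $a$ on $\mathbb R$, put
$$v_n(a)=\frac1{n\gamma(n)^{1/2}}\sum_ja(j/n)e_j,\qquad \mathcal Ra(s)=\int|s-u|^{-\alpha}a(u)\,du .$$
By Karamata's theorem, $(n\gamma(n))^{-1}\sum_{0\le j\le nx}\gamma(j)\to x^{1-\alpha}/(1-\alpha)$, uniformly for bounded $x\ge0$. Hence
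$$\gamma(n)^{-1/2}\langle e_i,v_n(a)\rangle=\mathcal Ra(i/n)+o(1),$$
uniformly for bounded $i/n$. It follows that $\|v_n(a)\|$ is bounded and that
$$\langle f_n,v_n(a)^{\otimes q}\rangle\to\int_0^1(\mathcal Ra)^q .\tag{10}$$

The functions $\mathcal Ra$ are dense in $L^q(0,1)$. Indeed, suppose an element $b$ of the dual space annihilates them all. Then $|\cdot|^{-\alpha}*b=0$ almost everywhere on $\mathbb R$. Taking Fourier transforms gives $b=0$.

Fix $r$. Choose $a_1,\dots,a_{2r+1}$ so that the $\mathcal Ra_j$ approximate the indicators of disjoint subintervals of $(0,1)$. The form
$$\Psi(t)=\int_0^1\Big(\sum_jt_j\mathcal Ra_j\Big)^q$$
is then as close as we wish to a fixed diagonal form $\sum_jc_jt_j^q$ with all $c_j>0$. So we may assume that $\nabla\Psi$ has no zero in $\mathbb C^{2r+1}\setminus\{0\}$.

Suppose that $\operatorname{dist}(f_n,\Sigma_r)\to0$ along a subsequence. Evaluate the approximating sums on $v_n(\sum_jt_ja_j)^{\otimes q}$. Their factors become forms in $t$ with bounded coefficients. By (10), after a further extraction,
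$$\Psi=\sum_{i\le r}A_iB_i,$$
where the $A_i,B_i$ are homogeneous of positive degree. These $2r$ forms have a common zero in $\mathbb C^{2r+1}\setminus\{0\}$, and $\nabla\Psi$ vanishes there. This contradiction completes the proof. ∎

## References

[AH] T. Ananyan, M. Hochster, Small subalgebras of polynomial rings and Stillman's conjecture, *J. Amer. Math. Soc.* 33 (2020).

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BDE] A. Bik, J. Draisma, R. Eggermont, Polynomials and tensors of bounded strength, *Commun. Contemp. Math.* 21 (2019).

[BDH] S. Bourguin, T. Dang, Y. Hu, Non-central limit of densities of some functionals of Gaussian processes, arXiv:2406.12722.

[Be] I. N. Bernstein, The analytic continuation of generalized functions with respect to a parameter, *Funct. Anal. Appl.* 6 (1972).

[BKZ] V. Bogachev, E. Kosov, G. Zelenov, Fractional smoothness of distributions of polynomials and a fractional analog of the Hardy–Landau–Littlewood inequality, *Trans. Amer. Math. Soc.* 370 (2018).

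[CW] A. Carbery, J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, *Math. Res. Lett.* 8 (2001).

[DM] R. Dobrushin, P. Major, Non-central limit theorems for non-linear functionals of Gaussian fields, *Z. Wahrsch. Verw. Gebiete* 50 (1979).

[ESS] D. Erman, S. Sam, A. Snowden, Big polynomial rings and Stillman's conjecture, *Invent. Math.* 218 (2019).

[GW] W. T. Gowers, J. Wolf, Linear forms and higher-degree uniformity for functions on $\mathbb F_p^n$, *Geom. Funct. Anal.* 21 (2011).

[HLN] Y. Hu, F. Lu, D. Nualart, Convergence of densities of some functionals of Gaussian processes, *J. Funct. Anal.* 266 (2014).

[HMP1] R. Herry, D. Malicet, G. Poly, Superconvergence phenomenon in Wiener chaoses, *Ann. Probab.* 52 (2024).

[HMP2] R. Herry, D. Malicet, G. Poly, Limit distributions for polynomials with independent and identically distributed entries, arXiv:2412.06749.

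[Kan] D. Kane, A structure theorem for poorly anticoncentrated Gaussian chaoses and applications to the study of polynomial threshold functions, arXiv:1204.0543.

[Kas] M. Kashiwara, B-functions and holonomic systems, *Invent. Math.* 38 (1976).

[Kup] I. Kupka, Counterexample to the Morse–Sard theorem in the case of infinite-dimensional manifolds, *Proc. Amer. Math. Soc.* 16 (1965).

[Kus] S. Kusuoka, On the absolute continuity of the law of a system of multiple Wiener integral, *J. Fac. Sci. Univ. Tokyo* 30 (1983).

[KZ] E. Kosov, A. Zhukova, Nondegeneracy and regularity of polynomial pushforwards, arXiv:2608.01516.

[L] S. Lovett, The analytic rank of tensors and its applications, *Discrete Analysis* (2019).

[M] E. Moldavskaya, Malliavin smoothness of Hermite processes of arbitrary order and their Wiener integrals, arXiv:2609.13320.

[N] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer, 2006.

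[NNP] I. Nourdin, D. Nualart, G. Poly, Absolute continuity and convergence of densities for random vectors on Wiener chaos, *Electron. J. Probab.* 18 (2013).

[NP] D. Nualart, G. Peccati, Central limit theorems for sequences of multiple stochastic integrals, *Ann. Probab.* 33 (2005).

[T] M. Taqqu, Convergence of integrated processes of arbitrary Hermite rank, *Z. Wahrsch. Verw. Gebiete* 50 (1979).
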